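\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\kk{{\mathfrak k}}
\def\tk{{\mathfrak t}}
\def\Al{{\mathcal C}}
\def\Ad{\operatorname{Ad}}
\def\dist{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\begin{document}

\title[Wiener measure and affine Schubert varieties]{Wiener measure as a limit of Liouville measures on affine Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Wiener measure on a coadjoint orbit of a loop group is a limit of finite dimensional symplectic volumes. Take any compact simply connected simple Lie group, any orbit of positive level, and any sequence of Schubert varieties whose dimension goes to infinity. The Liouville measure, weighted by the exponential of minus the energy, converges to the law of a Brownian motion conditioned on the conjugacy class of its holonomy. For the based loop group, the random polynomial loops themselves converge to the Brownian loop in the adjoint group, in the sense of finite dimensional distributions.
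\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $b$ be a standard real Brownian motion. By Pitman's theorem \cite{pitman}, the process $r_t=b_t-2\inf_{s\le t}b_s$ is distributed as the norm of a Brownian motion in $\R^3$, and given $r_t$ the variable $b_t$ is uniform on $[-r_t,r_t]$. This uniform law has a geometric origin. Given its norm, a Gaussian vector of $\R^3$ is distributed according to the area of a sphere, and the area projects onto the uniform measure of a diameter. The same picture holds for every compact Lie group. The sphere becomes a coadjoint orbit, the area becomes its Liouville measure, and the projection becomes the Duistermaat--Heckman measure. Ph.~Biane, Ph.~Bougerol and N.~O'Connell \cite{bbo,bbobis} have identified the last one with the law of a Brownian motion given its Pitman transform.

For an affine Lie algebra the coadjoint orbits are infinite dimensional, and they carry no Liouville measure. I.~Frenkel \cite{frenkel} found a substitute: Kirillov's character formula remains true if one integrates with respect to a Wiener measure conditioned on the conjugacy class of its holonomy. This measure underlies the work of M.~Defosseux \cite{defo-hdr,defo-alcove} on Brownian motion in affine Weyl chambers, and its projection appears in the Pitman theorem of Bougerol and Defosseux \cite{boubou-defo} for $A_1^1$. The usual explanation of its role is the formal identity
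\begin{equation}\label{formal}
\text{conditioned Wiener measure}\;=\;\frac1Z\,e^{-\|A\|^2/2t}\,\frac{\omega^\infty}{\infty!},
\end{equation}
where $\omega$ is the symplectic form of the orbit. The formal use of the Duistermaat--Heckman formula on loop spaces was popularized by Atiyah \cite{atiyah}. Applied to (\ref{formal}), after the regularization of a divergent product of roots, it gives the heat kernel of a compact group as a sum over geodesics \cite{picken,wendt}. As far as we know, (\ref{formal}) itself has remained heuristic. The known finite dimensional approximations of the Wiener measure, such as those of Andersson and Driver \cite{AD}, use Riemannian volumes on piecewise geodesic paths and do not involve $\omega$.

A hint that more is true comes from the converse to Pitman's theorem proved by Defosseux and C.~Herent \cite{DH} in type $A_1^1$. They replace a crystal by a Demazure crystal, by requiring the string coordinates to vanish beyond an index $p$, and they recover a Brownian motion when $p$ goes to infinity. Demazure crystals quantize Schubert varieties, which are finite dimensional and do have a Liouville measure. In these terms, a key step of \cite[Section 7.2]{DH} says that, for the group $SU(2)$, one real coordinate has the law predicted by (\ref{formal}) in the limit.

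We prove that (\ref{formal}) holds as a limit theorem for the whole random path. This is true for every compact simply connected simple group, for every orbit, and along every sequence of Schubert varieties of growing dimension. No correction term and no regularization is needed.

Two facts lead to the result. The first one is combinatorial: the equivariant multiplicity of an affine Schubert variety of dimension $d$ is of order $1/d$ times that of \emph{each} of its Schubert divisors. It replaces the explicit law of the string coordinates used in \cite{DH}, and it gives the convergence of the Duistermaat--Heckman measures in all types. The second one is geometric: the Gaussian volume of a subvariety is monotone along the gradient flow of the energy. Hence the Laplace transform of the Liouville measure, evaluated at a nonconstant loop, is squeezed between values of the Duistermaat--Heckman transform.

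Let us mention two limits of our results. They concern an orbit of fixed level, and so they do not provide a path transformation in the time variable of \cite{DH}. Moreover, the convergence of the group valued loops is obtained only for the based loop group, modulo the center, and for finite dimensional distributions.

The theorems are stated in section \ref{statement}. Section \ref{loop} collects what we need about loop groups. The estimate on multiplicities is proved in section \ref{mult}, and Frenkel's measure is described in section \ref{brown}. Section \ref{limit} contains the proof of the main theorem, and section \ref{loops} deals with the loops.

\section{Statement of the theorems}\label{statement}

Let $K$ be a compact simply connected simple Lie group, with a maximal torus $T$ and Lie algebras $\kk\supset\tk$. Fix an invariant inner product $(\cdot|\cdot)$ on $\kk$, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and the norm of $L^2=L^2([0,1],\kk)$. The roots $\alpha\in R\subset\tk$ are normalized by $[x,e_\alpha]=2\pi i(\alpha|x)e_\alpha$. The fundamental alcove is
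$$\Al=\{x\in\tk: 0<(\alpha|x)<1\text{ for all }\alpha\in R_+\}.$$
Let $\mathcal K$ be the group of loops $\R/\Z\to K$ whose matrix entries are Laurent polynomials in $z=e^{2\pi is}$. It acts on $L^2$ by the gauge transformations
$$g\cdot A=\Ad(g)A-g'g^{-1}.$$
For $\lambda\in\overline\Al$, viewed as a constant function, the orbit $\mathcal O_\lambda=\mathcal K\cdot\lambda$ carries the Kirillov symplectic form $\omega$. It is the union of the Schubert varieties $X_w$, $w\in W^\lambda$. Here $W$ is the affine Weyl group, $W^\lambda$ is the set of minimal representatives of the cosets modulo the stabilizer of $\lambda$, and $X_w$ is a projective variety of complex dimension $d=\ell(w)$ (see section \ref{loop}). For $t>0$ we consider the probability measure on $X_w$
$$\P_{\lambda,w}=\frac1Z\,e^{-\|A\|^2/2t}\,\frac{\omega^d}{d!}.$$
To $A\in L^2$ we associate its primitive and its holonomy,
$$Y_A(s)=\int_0^sA(u)\,du,\qquad h_A'=h_AA,\quad h_A(0)=1.$$

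Let $\{B(s):0\le s\le1\}$ be a Brownian motion in $\kk$ with variance $t$ per unit time, and let $h$ be the solution of $dh=h\circ dB$, $h(0)=1$. We denote by $\P_\lambda$ the law of $(B,h)$ conditioned on $h(1)$ being conjugate to $e^\lambda$. It is defined for every $\lambda$ in section \ref{brown}.

\begin{theorem}\label{main}
Let $\lambda\in\overline\Al$ and $t>0$. When $w\in W^\lambda$ and $\ell(w)$ goes to infinity, the law of $Y_A$ under $\P_{\lambda,w}$ converges weakly, on $C([0,1],\kk)$, towards the law of $B$ under $\P_\lambda$.
\end{theorem}

For $\lambda=0$, the map $A\mapsto h_A$ identifies $\mathcal O_0$ with the group of based polynomial loops, and under $\P_0$ the process $h$ is the Brownian loop in $K$. For instance, the based loops in $SU(N)$ whose entries are trigonometric polynomials of degree at most $n$ form a Schubert variety.

\begin{theorem}\label{main-loops}
When $w\in W^0$ and $\ell(w)$ goes to infinity, the process $\{\Ad h_A(s):0\le s\le1\}$ under $\P_{0,w}$ converges, in the sense of finite dimensional distributions, towards $\{\Ad h(s):0\le s\le 1\}$ under $\P_0$.
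\end{theorem}

Without conditioning, the point of $\overline\Al$ which represents the class of $h(1)$ lies almost surely in $\Al$. It is distributed as the position at time $t$ of a Brownian motion started at $0$ and conditioned to remain in $\Al$. Up to a time inversion, this is the conditioned process of \cite{defo-alcove,boubou-defo,DH}. Integrating Theorem \ref{main} with respect to its law gives the following reconstruction of an unconditioned Brownian motion.

\begin{coro}
Choose $\lambda$ at random with this law, and then choose $A$ according to $\P_{\lambda,w}$. When $\ell(w)$ goes to infinity, $Y_A$ converges in law towards the Brownian motion $B$.
\end{coro}

\section{The loop group and its coadjoint orbits}\label{loop}

The facts recalled in this section are standard. See \cite[Chapters 3, 4 and 8]{PS} and \cite[Chapters 1, 7, 11 and 13]{kumar}.

\medskip
\paragraph{\bf The affine Weyl group.}
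An affine root is a function $\beta(x)=(\bar\beta|x)+n$ on $\tk$, with $\bar\beta\in R$ and $n\in\Z$. It is positive if it is positive on $\Al$, and then $n\ge0$. We set $\beta^\vee=2\bar\beta/|\bar\beta|^2$ and $s_\beta x=x-\beta(x)\beta^\vee$. The simple affine roots are $\alpha_0,\dots,\alpha_r$, with reflections $s_0,\dots,s_r$. They generate $W=W_0\ltimes Q^\vee$, where $W_0$ is the finite Weyl group, with longest element $w_0$, and $Q^\vee$ is the coroot lattice. Each element of $W$ acts on $\tk$ as a gauge transformation. The stabilizer $W_\lambda$ of $\lambda\in\overline\Al$ is finite, and we write $w_\lambda$ for its longest element.

For $x\in\Al$ and $\beta>0$, one has $ws_\beta<w$ in the Bruhat order if and only if $\beta(w^{-1}x)<0$. There are $\ell(w)$ such roots, so that $|w^{-1}x|$ is of order $\ell(w)$ for long elements. We write $w'\lessdot w$, and call $w'$ a cover, if $w'<w$ and $\ell(w')=\ell(w)-1$. Then $w'=ws_\beta$ for a unique $\beta>0$. Two comparable elements are joined by a chain of covers, and the product of any subword of a reduced word of $w$ is $\le w$. Finally, let $\kappa(w)$ be the dominant element of $W_0w^{-1}(0)$. The order on double cosets is the dominance order \cite{lusztig}:
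\begin{equation}\label{dominance}
\kappa(w)-\kappa(u)\in Q^\vee_+\quad\Longrightarrow\quad u\le \text{the longest element of }W_0wW_0 .
\end{equation}

\paragraph{\bf Schubert varieties.}
Let $\mathcal G$ be the group of polynomial loops in the complexification of $K$, and $\mathcal B$ its Iwahori subgroup. The flag variety is $\mathcal F=\mathcal K/T=\mathcal G/\mathcal B$, and $\mathcal O_\lambda$ is the quotient of $\mathcal G$ by a parabolic subgroup. The $\mathcal K$-invariant form
\begin{equation}\label{kks}
\omega_A(\xi\cdot A,\eta\cdot A)=\langle\xi,\eta'+[A,\eta]\rangle,\qquad \xi,\eta\in\operatorname{Lie}\mathcal K,
\end{equation}
is a K\"ahler form on $\mathcal O_\lambda$. For $w\in W^\lambda$, the variety $X_w$ is the closure of the $\mathcal B$-orbit of $w\lambda$. We write $\mathcal F_v$ for the Schubert varieties of $\mathcal F$. If $v=s_{i_1}\cdots s_{i_d}$ is reduced, the Bott--Samelson manifold $K_{i_1}\times_T\dots\times_TK_{i_d}/T$ is a resolution of $\mathcal F_v$, and of $X_v$ when $v\in W^\lambda$. Here $K_i\subset\mathcal K$ is the compact subgroup of semisimple rank one attached to $\alpha_i$.

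The torus $\mathbb T=T\times S^1$ acts, the circle by rotation of the loops, and it preserves the Schubert varieties. For $\nu\in L^2$ we set
$$H_\nu(A)=\tfrac12\|A-\nu\|^2 .$$
For $x\in\tk$, the function $H_x$ is a Hamiltonian of the one-parameter subgroup $A\mapsto\Ad(e^{\tau x})A(\cdot+\tau)$ of $\mathbb T$. Its weight on the root space of $\beta$ is $2\pi\beta(x)$. When $x\in\Al$, its fixed points in $\mathcal F_v$ are the points $u\mathcal B$, $u\le v$.

Through the fundamental representations, each Schubert variety of $\mathcal O_\lambda$ embeds holomorphically and $\mathbb T$-equivariantly into a finite product $M$ of finite dimensional projective spaces. The form $\omega$ is the restriction of a positive combination of the Fubini--Study forms. Hence $H_x$ is the restriction of a Hamiltonian on $M$, whose gradient flow is a one-parameter subgroup of $\mathbb T_\C$.

\medskip
\paragraph{\bf The Duistermaat--Heckman formula.}
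For a function $f$ on $\tk$, set
$$\partial_\beta f=\frac{f-f\circ s_\beta}{\beta},\qquad\partial_i=\partial_{\alpha_i}.$$
The product $\partial_w=\partial_{i_1}\cdots\partial_{i_d}$ does not depend on the reduced word of $w$. One has $\partial_u\partial_w=\partial_{uw}$ if $\ell(uw)=\ell(u)+\ell(w)$, and $\partial_u\partial_w=0$ otherwise \cite{KK}. For $w\in W^\lambda$ and $\nu\in L^2$ we define
$$V_w(\nu)=V^t_w(\lambda,\nu)=\int_{X_w}e^{-H_\nu/t}\,\frac{(\omega/t)^d}{d!},\qquad d=\ell(w).$$
This is essentially the Laplace transform that we have to study, since
\begin{equation}\label{laplace}
\E_{\lambda,w}\Big(e^{\langle\nu,A\rangle/t-\|\nu\|^2/2t}\Big)=\frac{V_w(\nu)}{V_w(0)}.
\end{equation}
The localization formula \cite{DuHe} on the Bott--Samelson manifold gives
\begin{equation}\label{DHformula}
V_w(x)=\partial_wG_\lambda(x),\quad x\in\tk,\qquad\text{where }G_\lambda(x)=e^{-|\lambda-x|^2/2t}.
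\end{equation}
Indeed, the contributions of its $2^d$ fixed points are the $2^d$ terms of $\partial_{i_1}\cdots\partial_{i_d}G_\lambda$. Since $G_\lambda$ is $W_\lambda$-invariant, it follows that for $u\in W$
\begin{equation}\label{left}
\partial_uV_w=\begin{cases}V_{uw}&\text{if }uw\in W^\lambda\text{ and }\ell(uw)=\ell(u)+\ell(w),\\0&\text{otherwise.}\end{cases}
\end{equation}

\section{Equivariant multiplicities of Schubert varieties}\label{mult}

In this section $x$ is a fixed point of $\Al$. The positive constants $c,c_0,c_1,\dots$ depend only on $K$, its inner product and $x$. We define real numbers $b_v^w=b_v^w(x)$ by
\begin{equation}\label{expansion}
\partial_wf(x)=\sum_{v\le w}\det(v)\,b_v^w\,f(v^{-1}x),
\end{equation}
with $b_v^w=0$ if $v\not\le w$, and we set $m_w=m_w(x)=b_e^w$. Up to sign, $b^w_v$ is the equivariant multiplicity of $\mathcal F_w$ at $v$. The number $m_w$ is the continuous analog of the Verma--Demazure character of \cite{DH}. We also set $y_w=w^{-1}x$. The first lemma consists of classical identities of the nil Hecke ring \cite{KK,kumar}.

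\begin{lemma}\label{nilhecke}
For $v\le w$ one has $0<b_v^w\le m_w$. Moreover
\begin{equation}\label{chevalley}
x-y_w=\sum_{ws_\beta\lessdot w}\frac{m_{ws_\beta}}{m_w}\,\beta^\vee,
\end{equation}
and for all $v,w$ and $i$,
\begin{equation}\label{right}
b_v^w-b_{vs_i}^w=\begin{cases}\alpha_i(y_v)\,b_v^{ws_i}&\text{if }ws_i>w,\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $q$ be a function such that every $\partial_\beta q$ is constant. The rule $\partial_i(qf)=(q\circ s_i)\partial_if+(\partial_iq)f$, applied along a reduced word, gives
$$\partial_w(qf)=(q\circ w^{-1})\,\partial_wf+\sum_{ws_\beta\lessdot w}(\partial_\beta q)\,\partial_{ws_\beta}f .$$
Comparing the coefficients of $f(y_v)$, we get
$$\big(q(y_v)-q(y_w)\big)\,b_v^w=\sum_{ws_\beta\lessdot w}(\partial_\beta q)\,b_v^{ws_\beta}.$$
Take first $q=-\frac12|\cdot-x|^2$. Then $\partial_\beta q=\frac12|\beta^\vee|^2\beta(x)>0$ for $\beta>0$, and so $q(y_v)>q(y_w)$ when $v<w$. As $b_w^w$ is the product of the $1/\gamma(x)$ over the positive roots $\gamma$ made negative by $w^{-1}$, an induction on $\ell(w)$ gives $b_v^w>0$. Taking $q$ linear and $v=e$ gives (\ref{chevalley}). Identity (\ref{right}) is obtained by reading the coefficient of $f(y_v)$ in $\partial_w\partial_if(x)$. It shows that $b_{vs_i}^w\le b_v^w$ when $vs_i>v$, whence $b_v^w\le m_w$.
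\end{proof}

Identity (\ref{chevalley}) says that the ratios $m_{w'}/m_w$ are of order $\ell(w)$ for some covers $w'$. Our aim is to prove this for all covers. Let $\varpi_1,\dots,\varpi_r$ be the fundamental weights of $R$, and
$$\phi_j(y)=\max_{u\in W_0}(u\varpi_j|y).$$
These functions are convex, Lipschitz and $W_0$-invariant. Since $R$ is irreducible, $\phi_j(y)\ge c|y|$. If $y$ lies on no wall of $W_0$, a single element of $W_0\varpi_j$ attains the maximum.

\begin{lemma}\label{covers}
An element $w$ has at most $2|R_+|$ covers, and each cover $w'$ satisfies
$$\phi_j(y_w)-c_1\le\phi_j(y_{w'})\le\phi_j(y_w),\qquad m_{w'}\le c_1\,\ell(w)\,m_w .$$
\end{lemma}

\begin{proof}
Let $L_1,\dots,L_n$ be the root hyperplanes of a given direction which separate $\Al$ from $y_w$, numbered starting from $\Al$. If $1<k<n$, the reflection in $L_k$ is obtained by reflecting successively in $L_n$, $L_{n-1}$ and $L_{k-1}$. Each of these hyperplanes separates the current point from $\Al$, so the length drops by at least three. Hence only $L_1$ and $L_n$ can give a cover, which proves the first assertion.

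Let $w'=ws_\beta$ be a cover, with $\beta=(\bar\beta|\cdot)+n$. By what precedes, $y_{w'}$ is within a bounded distance of $s_{\bar\beta}y_w$ or of $y_w$. This gives the lower bound on $\phi_j(y_{w'})$. Since $n\ge0$ and $\beta(y_w)<0$,
\begin{equation}\label{segment}
y_{w'}\text{ lies on the segment }[y_w,s_{\bar\beta}y_w],\text{ and in its interior if }n>0 .
\end{equation}
The upper bound on $\phi_j(y_{w'})$ follows by convexity.

Finally, choose a positive system in $R$ whose closed chamber contains $x-y_w$, and let $\mu$ be the half sum of its roots. For every cover one has $(\bar\beta|x-y_w)=\beta(x)-\beta(y_w)>0$. So $\bar\beta$ belongs to this system and $(\mu|\beta^\vee)\ge1$. Pairing (\ref{chevalley}) with $\mu$ gives $\sum_{w'}m_{w'}/m_w\le(\mu|x-y_w)\le c_1\ell(w)$.
\end{proof}

\begin{lemma}\label{descent}
For every $M>0$ there is an integer $n_M$ with the following property. If $\ell(w)$ is large enough, there is $u<w$ such that $n=\ell(w)-\ell(u)\le n_M$ and
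$$m_u\ge(c_2\,\ell(w))^n\,m_w,\qquad\phi_j(y_u)\le\phi_j(y_w)-M\quad\text{for all }j.$$
\end{lemma}

\begin{proof}
Fix $j$, and let $\mu\in W_0\varpi_j$ be the element such that $(\mu|y_w)=\phi_j(y_w)$. Pairing (\ref{chevalley}) with $-\mu$ gives, for $\ell(w)$ large,
$$\sum_{ws_\beta\lessdot w}\frac{m_{ws_\beta}}{m_w}\,(-\mu|\beta^\vee)=\phi_j(y_w)-(\mu|x)\ge c\,\ell(w).$$
The number of terms is bounded, and so are the $(\mu|\beta^\vee)$. Thus some cover $w'=ws_\beta$ satisfies
$$(\mu|\beta^\vee)\neq0\quad\text{and}\quad m_{w'}\ge c_0\,\ell(w)\,m_w .$$
We call the passage from $w$ to such a $w'$ a $j$-step.

Suppose first that $\beta(0)>0$. Then $\phi_j(y_{w'})<\phi_j(y_w)$. Otherwise, by (\ref{segment}), a maximizer at $y_{w'}$ would also be a maximizer at both $y_w$ and $s_{\bar\beta}y_w$. It would then be equal to both $\mu$ and $s_{\bar\beta}\mu$, which are distinct.

Suppose now that $\beta(0)=0$. Then $\bar\beta\in R_+$ is negative at $y_w$, and the reflection strictly decreases the number of roots of $R_+$ which are negative at the current point. This can happen at most $|R_+|$ times in a row.

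Thus $\phi_j$ strictly decreases during any $|R_+|+1$ consecutive $j$-steps. Its values on $Wx$ lie in the finitely many cosets $(\mu|x)+\Z$, $\mu\in W_0\varpi_j$. Hence each strict decrease is bounded below by a positive constant, and a bounded number of $j$-steps lowers $\phi_j$ by $M$. We do this successively for $j=1,\dots,r$. By Lemma \ref{covers}, no $\phi_j$ ever increases. All the elements met have length at least $\ell(w)/2$, so we can take $c_2=c_0/2$.
\end{proof}

\begin{lemma}\label{bruhat}
There is $M_0$ such that $u\le w$ as soon as $\phi_j(y_u)\le\phi_j(y_w)-M_0$ for all $j$.
\end{lemma}

\begin{proof}
Proper parabolic subgroups of $W$ are finite, so every sufficiently long reduced word contains all the generators. Hence there is $L$ such that every reduced word of length $L$ contains every word of length at most $\ell(w_0)$ as a subword. If $M_0$ is large, the hypothesis forces $\ell(w)\ge2L$. Write a reduced factorization $w=aw_1a'$ with $\ell(a)=\ell(a')=L$. By the subword property, every element of $W_0w_1W_0$ is $\le w$.

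Now $(\varpi_j|\kappa(v))=\phi_j(v^{-1}0)=\phi_j(y_v)+O(1)$ for every $v$, and $\phi_j(y_{w_1})=\phi_j(y_w)+O(1)$. So for $M_0$ large the element $\kappa(w_1)-\kappa(u)$ of $Q^\vee$ has a nonnegative pairing with every $\varpi_j$. We conclude by (\ref{dominance}).
\end{proof}

\begin{prop}\label{harnack}
For every cover $w'\lessdot w$,
$$c_3\,\ell(w)\,m_w\le m_{w'}\le c_1\,\ell(w)\,m_w .$$
\end{prop}

\begin{proof}
Only the lower bound remains to be proved. As the $m_w$ are positive, we may suppose that $\ell(w)$ is large. Let $u$ be given by Lemma \ref{descent} with $M=M_0+c_1$. By Lemmas \ref{covers} and \ref{bruhat} one has $u\le w'$. So $u$ is joined to $w'$ by a chain of $n-1$ covers, and Lemma \ref{covers} gives
$$(c_2\ell(w))^nm_w\le m_u\le(c_1\ell(w))^{n-1}m_{w'}.$$
Since $n$ is bounded, the result follows.
\end{proof}

\begin{coro}\label{equidistribution}
For all $v$ and all $w\ne e$,
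$$0\le1-\frac{b_v^w}{m_w}\le c_4\,\frac{\ell(v)^2}{\ell(w)}.$$
\end{coro}

\begin{proof}
If $vs_i>v$ then $0<\alpha_i(y_v)\le c(1+\ell(v))$. If $ws_i>w$ then $b_v^{ws_i}\le m_{ws_i}\le m_w/(c_3\ell(w))$. We sum (\ref{right}) along a reduced word of $v$.
\end{proof}

\section{The Brownian counterpart}\label{brown}

Let $p_t$ be the heat kernel of $K$, that is, the density of $h(1)$ with respect to the Haar probability measure $dk$. It is a central function. For $y\in K$, the Brownian bridge from $1$ to $y$ has density $p_{t(1-\tau)}(h(\tau)^{-1}y)/p_t(y)$ on the time interval $[0,\tau]$, $\tau<1$. It is a semimartingale on the closed interval $[0,1]$ (see \cite{bismut}), so that $B=\int h^{-1}\circ dh$ is a continuous semimartingale on $[0,1]$. We define $\P_\lambda$ as the average over $k\in K$ of the laws of the bridges ending at $ke^\lambda k^{-1}$. For $\nu\in L^2$, let
$$\Theta(\nu)=\Theta_t(\lambda,\nu)=\int_Kp_t\big(ke^\lambda k^{-1}h_\nu(1)^{-1}\big)\,dk .$$
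This function is positive and continuous on $L^2$. It is gauge invariant, because $h_{g\cdot\nu}(1)=g(0)h_\nu(1)g(0)^{-1}$. It tends to $1$ uniformly when $t$ goes to infinity.

We shall use twice the following identity, which is checked by differentiation:
\begin{equation}\label{factor}
h_{\nu+S}=h_U\,h_\nu,\qquad\text{where }U=\Ad(h_\nu)S .
\end{equation}
The next formula is due to Frenkel \cite{frenkel}. We recall its proof.

\begin{prop}\label{frenkel}
If $\nu\in L^2$ vanishes on $[\tau,1]$ for some $\tau<1$, then
$$\E_\lambda\Big(\exp\Big(\frac1t\int_0^1(\nu|dB)-\frac{\|\nu\|^2}{2t}\Big)\Big)=\frac{\Theta(\nu)}{\Theta(0)}.$$
\end{prop}

\begin{proof}
By the Cameron--Martin formula, the exponential adds the drift $\nu$ to the unconditioned process $B$. By (\ref{factor}) in Stratonovich form, $h$ becomes $\tilde hh_\nu$, where $\tilde h$ is again a Brownian motion in $K$. So the expectation under the bridge ending at $y$ is
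$$\frac{\E\big(p_{t(1-\tau)}(h_\nu(1)^{-1}\tilde h(\tau)^{-1}y)\big)}{p_t(y)}=\frac{p_t(yh_\nu(1)^{-1})}{p_t(y)}.$$
We average over the class of $e^\lambda$, on which $p_t$ is equal to $\Theta(0)$.
\end{proof}

For $\mu,x\in\tk$, let
$$N_t(\mu,x)=\sum_{v\in W}\det(v)\,e^{-|v\mu-x|^2/2t},\qquad\Delta(x)=\prod_{\alpha\in R_+}\sin\pi(\alpha|x).$$
The expansion of $p_t$ in characters, Weyl's formula and Poisson summation give the classical identity \cite{frenkel}
\begin{equation}\label{poisson}
N_t(\mu,x)=c_t\,\Delta(\mu)\,\Delta(x)\,\Theta_t(\mu,x),\qquad c_t>0 .
\end{equation}

\section{The limit of the Liouville measures}\label{limit}

Let $J(A)$ be the orthogonal projection of $Y_A(1)$ on $\tk$. It is the moment map of $T$. We are going to establish the following commutative diagram, in which the horizontal arrows are limits when $\ell(w)$ goes to infinity.
$$\begin{array}{ccc}
\P_{\lambda,w}&\xrightarrow{\hspace{2cm}}&\P_\lambda\\[4pt]
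\Big\downarrow{\scriptstyle J}&&\Big\downarrow{\scriptstyle J}\\[8pt]
\begin{array}{c}\text{Duistermaat--Heckman}\\ \text{measure of }X_w\end{array}&\xrightarrow{\hspace{2cm}}&\begin{array}{c}\text{affine Duistermaat--Heckman}\\ \text{measure}\end{array}
\end{array}$$
The Laplace transforms of the lower row are given by the restrictions of $V_w$ and $\Theta$ to $\tk$, and those of the upper row by the same functions on $L^2$. We prove the lower convergence first, and then we lift it. Throughout, $\lambda\in\overline\Al$ is fixed, $w$ belongs to $W^\lambda$, and $\tilde w=ww_\lambda$. We write $D$ for the diameter of $\Al$.

\subsection{The lower arrow of the diagram}

\begin{lemma}\label{apriori}
For $x,x'\in\overline\Al$ and $v\in W$,
$$V_w(v^{-1}x)\le V_w(x)\le e^{D^2/2t}\,V_w(x').$$
\end{lemma}

\begin{proof}
By (\ref{left}), $\partial_iV_w\ge0$ on $\tk$. Hence $V_w(y)\le V_w(s_iy)$ whenever $\alpha_i(y)<0$. Finitely many such reflections bring any point into $\overline\Al$, which gives the first inequality. In particular $V_w$ attains its maximum over $\tk$ at a point $x_*\in\overline\Al$. By (\ref{laplace}), the function $y\mapsto\log V_w(y)+|y-x_*|^2/2t$ is convex. It is critical at $x_*$, hence minimal there. This gives the second inequality.
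\end{proof}

\begin{lemma}\label{numerator}
There is a constant $c_{t,\lambda}>0$ such that, for every $x\in\Al$,
$$\lim_{\ell(w)\to\infty}\frac{V_w(x)}{m_{\tilde w}(x)}=c_{t,\lambda}\,\Delta(x)\,\Theta(x).$$
\end{lemma}

\begin{proof}
By (\ref{expansion}), Corollary \ref{equidistribution} and dominated convergence,
\begin{equation}\label{convN}
\frac{\partial_{\tilde w}G_\mu(x)}{m_{\tilde w}(x)}=\sum_{v\in W}\det(v)\,\frac{b_v^{\tilde w}}{m_{\tilde w}}\,e^{-|v\mu-x|^2/2t}\longrightarrow N_t(\mu,x).
\end{equation}
Both sides extend to entire functions of $\mu\in\tk_\C$, and the convergence is locally uniform there. When $\lambda\in\Al$, we conclude by (\ref{DHformula}) and (\ref{poisson}).

In general, let $\Delta_\lambda$ be the product of the positive affine roots which vanish at $\lambda$. Then $\partial_{w_\lambda}f=\Delta_\lambda^{-1}\sum_{u\in W_\lambda}\det(u)f\circ u^{-1}$. Take $\lambda$ as the origin of $\tk$. The quotient
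$$\frac{\sum_{u\in W_\lambda}\det(u)\,e^{(u\mu|y)/t}}{\Delta_\lambda(\mu)\Delta_\lambda(y)}$$
is entire, and at $\mu=0$ it is a positive constant, independent of $y$. It follows that $\partial_{w_\lambda}G_\mu/\Delta_\lambda(\mu)$ tends to $cG_\lambda$ when $\mu$ tends to $\lambda$, with $c>0$. As $\partial_{\tilde w}=\partial_w\partial_{w_\lambda}$, the function $\partial_{\tilde w}G_\mu(x)/\Delta_\lambda(\mu)$ is equal to $cV_w(x)$ at $\mu=\lambda$.

Both sides of (\ref{convN}) are anti-invariant in $\mu$ under $W_\lambda$, hence divisible by $\Delta_\lambda(\mu)$. By Cauchy's formula the quotients converge as well. We evaluate them at $\mu=\lambda$. The lemma follows from (\ref{poisson}), since $\Delta/\Delta_\lambda$ is positive at $\lambda$.
\end{proof}

The first limit below shows that the product of all the affine roots needs no regularization, if it is computed along Schubert varieties.

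\begin{prop}\label{lower}
Let $x,x'\in\Al$ and $v\in W$. When $\ell(w)$ goes to infinity,
$$\frac{m_{\tilde w}(x)}{m_{\tilde w}(x')}\longrightarrow\frac{\Delta(x')}{\Delta(x)},\qquad\frac{V_w(v^{-1}x)}{V_w(x')}\longrightarrow\frac{\Theta(x)}{\Theta(x')}.$$
\end{prop}

\begin{proof}
By Lemmas \ref{apriori} and \ref{numerator}, for every $t>0$,
$$\limsup_{\ell(w)\to\infty}\Big|\log\frac{m_{\tilde w}(x)\Delta(x)}{m_{\tilde w}(x')\Delta(x')}\Big|\le\frac{D^2}{2t}+\Big|\log\frac{\Theta_t(\lambda,x)}{\Theta_t(\lambda,x')}\Big| .$$
The left hand side does not depend on $t$, and the right hand side tends to $0$ when $t$ goes to infinity. This proves the first limit. With Lemma \ref{numerator}, it proves the second one for $v=e$.

The system (\ref{expansion}) is triangular with nonzero diagonal. So there are numbers $a_u$, depending only on $x$, $u$ and $v$, such that for every $f$
$$f(v^{-1}x)=f(x)+\sum_{e\ne u\le v}a_u\,\partial_uf(x).$$
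The coefficient of $f(x)$ is found by taking $f=1$. By (\ref{left}), $\partial_uV_w$ is either zero or $V_{uw}$. In the latter case, Lemma \ref{numerator} and Proposition \ref{harnack} give
$$\frac{V_{uw}(x)}{V_w(x)}\sim\frac{m_{u\tilde w}(x)}{m_{\tilde w}(x)}=O\big(\ell(w)^{-\ell(u)}\big).$$
Hence $V_w(v^{-1}x)/V_w(x)$ tends to $1$.
\end{proof}

\subsection{The upper arrow of the diagram}

The computation in the next lemma is a variant of the one which gives the convexity of the Chow norm \cite{zhang}.

\begin{lemma}\label{monotone}
Let $(M,\omega)$ be a compact K\"ahler manifold. Let $H$ be a smooth real function such that the flow $\varphi_\tau$ of $-\nabla H$ is holomorphic, and let $Y\subset M$ be an irreducible subvariety of dimension $d\ge1$. Then
$$\tau\mapsto\int_{\varphi_\tau(Y)}e^{-H}\frac{\omega^d}{d!}$$
is nondecreasing.
\end{lemma}

\begin{proof}
It is enough to differentiate at $\tau=0$. All the forms are pulled back to a resolution of $Y$, on which Stokes' formula applies. Set $\eta=\iota_{\nabla H}\omega$, so that $\mathcal L_{\nabla H}\omega=d\eta$. The derivative is
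$$\int_Ye^{-H}\Big(|\nabla H|^2\frac{\omega^d}{d!}-d\eta\wedge\frac{\omega^{d-1}}{(d-1)!}\Big)=\int_Ye^{-H}\Big(|\nabla H|^2\frac{\omega^d}{d!}-dH\wedge\eta\wedge\frac{\omega^{d-1}}{(d-1)!}\Big).$$
At a smooth point of $Y$, let $\xi$ be the orthogonal projection of $\nabla H$ on the tangent space. This space is complex, so $\eta$ restricts to $\iota_\xi\omega$ on it, and
$$dH\wedge\eta\wedge\frac{\omega^{d-1}}{(d-1)!}=dH(\xi)\frac{\omega^d}{d!}=|\xi|^2\frac{\omega^d}{d!}.$$
The derivative is therefore $\int_Y|\nabla H-\xi|^2e^{-H}\omega^d/d!\ge0$.
\end{proof}

\begin{prop}\label{sandwich}
Let $x\in\Al$, and let $g\in\mathcal K$ be such that $gT\in\mathcal F_v$. For every $w\in W^\lambda$ with $w\ne e$,
$$\min_{u\le v}V_w(u^{-1}x)\le V_w(g^{-1}\cdot x)\le V_w(x).$$
\end{prop}

\begin{proof}
The variety $X_w$ is stable under $\mathcal B$. So for $g\in\mathcal G$ the variety $gX_w$ depends only on $g\mathcal B$, and we can define on $\mathcal F_v$
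$$\Psi(g\mathcal B)=\int_{gX_w}e^{-H_x/t}\frac{(\omega/t)^d}{d!}.$$
An element $g\in\mathcal K$ preserves $\omega$ and satisfies $\|g\cdot A-x\|=\|A-g^{-1}\cdot x\|$. Hence
$$\Psi(g\mathcal B)=V_w(g^{-1}\cdot x),\qquad g\in\mathcal K .$$
Since $\mathcal F_v$ is a quotient of the compact set $K_{i_1}\times\dots\times K_{i_{\ell(v)}}$, this formula shows that $\Psi$ is continuous.

All the varieties $gX_w$, $g\mathcal B\in\mathcal F_v$, lie in a single Schubert variety, which we embed into $M$ as in section \ref{loop}. The flow of $-\nabla H_x$ is a one-parameter subgroup $a_\tau$ of $\mathbb T_\C$. It preserves $X_w$, and so it maps $gX_w$ to the variety attached to the point $a_\tau g\mathcal B$ of $\mathcal F_v$. By Lemma \ref{monotone}, applied to $\omega/t$ and $H_x/t$, the function $\tau\mapsto\Psi(a_\tau g\mathcal B)$ is nondecreasing.

When $\tau\to\pm\infty$, the point $a_\tau g\mathcal B$ converges to a fixed point $u_\pm\mathcal B$, with $u_\pm\le v$. Therefore
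$$V_w(u_-^{-1}x)\le V_w(g^{-1}\cdot x)\le V_w(u_+^{-1}x),$$
and the last term is at most $V_w(x)$ by Lemma \ref{apriori}.
\end{proof}

Every smooth $\nu$ is gauge equivalent, by a smooth loop, to a point of $\overline\Al$. Polynomial loops are dense among smooth ones \cite[Proposition 3.5.3]{PS}. Hence $\mathcal K\cdot\Al$ is dense in $L^2$. As $V_w$ is continuous, Proposition \ref{sandwich} and Lemma \ref{apriori} give a Gaussian bound which does not depend on the Schubert variety.

\begin{coro}\label{domination}
For every $\nu\in L^2$ one has $V_w(\nu)\le e^{D^2/2t}V_w(0)$. Equivalently,
$$\E_{\lambda,w}\big(e^{\langle\nu,A\rangle}\big)\le e^{D^2/2t}\,e^{t\|\nu\|^2/2},\qquad\nu\in L^2.$$
\end{coro}

We can now prove the upper convergence, which contains Theorem \ref{main}.

\begin{theorem}\label{upper}
When $\ell(w)$ goes to infinity, $V_w(\nu)/V_w(0)$ converges to $\Theta(\nu)/\Theta(0)$ for every $\nu\in L^2$, and the law of $Y_A$ under $\P_{\lambda,w}$ converges weakly towards the law of $B$ under $\P_\lambda$.
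\end{theorem}

\begin{proof}
Fix $x'\in\Al$, and let $\nu=g^{-1}\cdot x$ with $g\in\mathcal K$ and $x\in\Al$. The bounds of Proposition \ref{sandwich} involve a finite set of elements $u$, which does not depend on $w$. So Proposition \ref{lower} and the gauge invariance of $\Theta$ give
\begin{equation}\label{dense}
\frac{V_w(\nu)}{V_w(x')}\longrightarrow\frac{\Theta(x)}{\Theta(x')}=\frac{\Theta(\nu)}{\Theta(x')}.
\end{equation}
The functions $\nu\mapsto e^{\|\nu\|^2/2t}V_w(\nu)/V_w(x')$ are convex and positive. By Corollary \ref{domination} and Lemma \ref{apriori}, they are uniformly bounded on each ball of $L^2$. They are thus uniformly Lipschitz on each ball, and (\ref{dense}) extends from $\mathcal K\cdot\Al$ to the whole of $L^2$. Dividing by the case $\nu=0$ gives the first assertion.

We apply it to step functions which vanish near $1$. By (\ref{laplace}) and Proposition \ref{frenkel}, the finite dimensional distributions of $Y_A$ on $[0,1)$ converge to those of $B$ under $\P_\lambda$. Corollary \ref{domination}, applied to $\nu=\xi\,1_{[s,s']}$ with $\xi\in\kk$, gives
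$$\E_{\lambda,w}\big(|Y_A(s')-Y_A(s)|^4\big)\le c\,|s'-s|^2,$$
with $c$ independent of $w$. By Kolmogorov's criterion the laws are tight on $C([0,1],\kk)$, and the theorem follows.
\end{proof}

\section{Convergence of the loops}\label{loops}

The holonomy is not a continuous function of $Y_A$, so Theorem \ref{main-loops} needs a further argument. We deform the orbit $\mathcal O_0$ into a neighbouring orbit $\mathcal O_x$. Theorem \ref{main} says that the holonomy of the limit moves by a distance $|x|$. This is the largest displacement allowed by the size of the deformation, and we shall see that it determines the loop.

Let $w\in W^0$ and $d=\ell(w)$. The variety $\mathcal F_{ww_0}$ is the preimage of $X_w$ in $\mathcal F$. We identify it with $X_w\times K/T$ by $gT\mapsto(A,kT)$, where $A=g\cdot0$ and $k=g(0)$. Then $g=h_A^{-1}k$, and for $x\in\tk$,
$$g\cdot x=A+S,\qquad S(s)=\Ad\big(h_A(s)^{-1}k\big)x .$$
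Let $\Q_0=\P_{0,w}\otimes dk$. For $x\in\Al$, let $\Q_x$ be the probability measure on $\mathcal F_{ww_0}$ under which $g\cdot x$ has law $\P_{x,ww_0}$. We fix $x\in\Al$ so small that $|(\alpha|x)|\le\frac12$ for all roots and that $\dist(1,e^x)=|x|$.

\begin{lemma}\label{contiguity}
There is a constant $c$ such that $\Q_0(\mathcal E)\le c\,\Q_x(\mathcal E)^{1/2}$ for all $w$ of large length and all events $\mathcal E$.
\end{lemma}

\begin{proof}
Let $\mathfrak g=\kk_\C$, and let $\mathfrak n_-$ be the span of its negative root spaces. Left translation by $g\in\mathcal K$ identifies the tangent space of $\mathcal F$ at $gT$ with $\mathfrak n_-\oplus z^{-1}\mathfrak g[z^{-1}]$. For $y\in\tk$, let $\omega_y$ be the pullback of the form (\ref{kks}) by $gT\mapsto g\cdot y$, viewed as a Hermitian form. It is diagonal with respect to the $L^2$ product. Up to a common positive factor, its eigenvalue on $\mathfrak g_{-\alpha}z^{-n}$ is $n+(\alpha|y)$, where $\alpha\in R\cup\{0\}$.

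Over a smooth point of $X_w$, the tangent space of $\mathcal F_{ww_0}$ contains the vertical space $\mathfrak n_-$. It is therefore of the form $\mathfrak n_-\oplus E$, where $E$ is a complex subspace of $z^{-1}\mathfrak g[z^{-1}]$ of dimension $d$. When $|(\alpha|y)|\le\frac12$ for all roots, $\omega_y$ is positive on $E$, and we set
$$\rho_y=e^{-\|g\cdot y\|^2/2t}\,\frac{\det(\omega_y|_E)}{\det(\omega_0|_E)}.$$
We integrate with respect to $\frac{(\omega/t)^d}{d!}\otimes dk$. Then $\Q_0$ and $\Q_x$ have densities proportional to $\rho_0$ and $\rho_x$. Moreover
$$\int\rho_0=V^t_w(0,0),\qquad\int\rho_x=\frac{c'\,V^t_{ww_0}(x,0)}{\prod_{\alpha\in R_+}(\alpha|x)},$$
with $c'$ independent of $w$. By Lemmas \ref{apriori} and \ref{numerator}, both integrals are of the order of $m_{ww_0}(x')$, for any fixed $x'\in\Al$. The same holds for $\int\rho_{-x}$, which is equal to $\int\rho_{-w_0x}$ by the change of variable $kT\mapsto kw_0T$.

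Consider $\log\rho_{\tau x}$ for $\tau\in[-1,1]$. The second derivative of $\|g\cdot\tau x\|^2$ is $2|x|^2$. That of $\log\det(\omega_{\tau x}|_E)$ is minus the squared Hilbert--Schmidt norm of $(\omega_x-\omega_0)|_E$ with respect to $\omega_{\tau x}$. This norm is at most the corresponding norm on the whole of $z^{-1}\mathfrak g[z^{-1}]$. Hence
$$\frac{d^2}{d\tau^2}\log\rho_{\tau x}\ge-\frac{|x|^2}t-\sum_{n\ge1}\sum_{\alpha\in R}\frac{(\alpha|x)^2}{(n-\frac12)^2},$$
which is a finite constant. It follows that $\rho_0\le c''\sqrt{\rho_x\rho_{-x}}$ with $c''$ independent of $w$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-loops}]
Let $\Pi_n$ be the orthogonal projection of $L^2$ on the functions which are constant on each interval $[j/n,(j+1)/n)$. We set $h^n=h_{\Pi_nA}$, which is a continuous function of $Y_A$. In this proof, limits are taken by letting first $\ell(w)$ and then $n$ go to infinity.

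For a continuous semimartingale $B$, the holonomies of its piecewise linear interpolations converge to $h$ uniformly, in probability \cite{HDL}. So Theorem \ref{main} shows that, under $\Q_0$, the process $h^n$ converges in law to the Brownian loop, for the uniform topology. In particular $h^n(1)$ tends to $1$. In the same way, under $\Q_x$,
$$\dist\big(1,h_{\Pi_n(A+S)}(1)\big)\longrightarrow|x|$$
in probability. By Lemma \ref{contiguity} this also holds under $\Q_0$, which is the measure used from now on.

By (\ref{factor}), $h_{\Pi_n(A+S)}=h_Uh^n$ with $U=\Ad(h^n)\Pi_nS$. Thus $\dist(1,h_U(1))$ tends to $|x|$ in probability. On the other hand
$$\dist(1,h_U(1))\le\|U\|=\|\Pi_nS\|\le\|S\|=|x|.$$
This has two consequences. First, $\|S-\Pi_nS\|^2=|x|^2-\|\Pi_nS\|^2$ tends to $0$. Second, the $L^2$ distance from $U$ to the constant functions tends to $0$.

To see the second point, consider a deterministic sequence $U_j$ with $\|U_j\|\le|x|$ and $\dist(1,h_{U_j}(1))\to|x|$, and a weak limit point $U_\infty$. The holonomy is continuous for the weak topology on bounded sets, so $\dist(1,h_{U_\infty}(1))=|x|\ge\|U_\infty\|$. Hence $h_{U_\infty}$ is a minimizing geodesic with constant speed. Then $U_\infty$ is constant, of norm $|x|$, and the convergence is strong.

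Let $\Gamma(s)=\Ad(h^n(s)h_A(s)^{-1})$. We have shown that the bounded function $s\mapsto\Gamma(s)\Ad(k)x$ becomes constant in $L^2$, in probability. The variable $k$ is uniform and independent of $A$, and the adjoint representation is irreducible. By Schur's orthogonality relations,
\begin{equation}\label{L2}
\int_0^1\!\!\int_0^1\E\big(|\Gamma(s)-\Gamma(s')|^2\big)\,ds\,ds'\longrightarrow0,
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm.

It remains to pass from (\ref{L2}) to fixed times. Since the operators involved are orthogonal,
\begin{equation}\label{increments}
|\Gamma(s)-\Gamma(s')|=\big|\Ad\big(h_A(s)^{-1}h_A(s')\big)-\Ad\big(h^n(s)^{-1}h^n(s')\big)\big| .
\end{equation}
The measure $\P_{0,w}$ is invariant under rotations, so the law of $h_A(s)^{-1}h_A(s')$ depends only on $s'-s$. By (\ref{L2}), (\ref{increments}) and the continuity of the Brownian loop, we get
$$\lim_{\delta\to0}\ \limsup_{\ell(w)\to\infty}\ \frac1\delta\int_{-\delta}^{\delta}\E\big(|\Ad h_A(u)-1|^2\big)\,du=0,$$
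where $h_A$ is extended periodically.

Now fix $s$, and choose $\sigma$ and $\sigma'$ independently and uniformly among the points of $[0,1]$ within distance $\delta$ of $s$ and of $0$ respectively. By (\ref{increments}), the last display and the convergence of $h^n$, the upper limits of $\E|\Gamma(s)-\Gamma(\sigma)|^2$ and $\E|\Gamma(0)-\Gamma(\sigma')|^2$ tend to $0$ with $\delta$. For fixed $\delta$, (\ref{L2}) shows that $\E|\Gamma(\sigma)-\Gamma(\sigma')|^2$ tends to $0$. As $\Gamma(0)=1$, we conclude that $\Ad h_A(s)-\Ad h^n(s)$ tends to $0$ in probability for every $s$. Since $h^n$ converges in law to the Brownian loop, the theorem is proved.
\end{proof}

\end{document}
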